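\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\MB}{M_{\mathrm{B}}}
\newcommand{\MD}{M_{\mathrm{Dol}}}
\newcommand{\uni}{\mathrm{uni}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Gr}{\operatorname{Gr}}
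\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}

\begin{document}

\title[$P=W$ for wild character varieties]{Factorisation of Stokes data and the\\ $P=W$ conjecture for wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $P=W$ conjecture matches the weight filtration of a character variety with the perverse filtration of a Hitchin system. It is now a theorem for regular singularities, and the work of Hausel, Mereb and Wong suggests that it persists for irregular ones. In this article, we prove it for all generic wild character varieties whose irregular poles have regular semisimple leading terms. The rank, the genus, and the number and orders of the poles are arbitrary. Following the factorisation of Euler continuants studied by Fairon and Fern\'andez, we compare the Stokes data with a fusion product of simpler pieces. This places the wild character variety inside a tame one as an open subset, and we show that the restriction map in cohomology is surjective. We also obtain that the cohomology ring is generated by tautological classes, and that it satisfies the curious hard Lefschetz theorem.
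\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The $P=W$ conjecture}
Non-abelian Hodge theory gives a diffeomorphism between a character variety $\MB$ and a moduli space of Higgs bundles $\MD$. The cohomology of the affine variety $\MB$ carries Deligne's weight filtration $W$. The cohomology of $\MD$ carries the perverse filtration $P$ of the Hitchin map. De Cataldo, Hausel and Migliorini \cite{dCHM} conjectured that
\begin{equation}\label{eq:PW}
 P_kH^*(\MD)=W_{2k}H^*(\MB)=W_{2k+1}H^*(\MB)\qquad\text{for all }k,
\end{equation}
and they proved this in rank two. Proofs in every rank were given by Maulik and Shen \cite{MS}, by Hausel, Mellit, Minets and Schiffmann \cite{HMMS}, who also treat simple poles, and by Maulik, Shen and Yin \cite{MSY}. All these proofs use that the cohomology ring is generated by tautological classes.

Both spaces, and the diffeomorphism between them, still exist when poles of higher order are allowed \cite{Sa,BB}. Then $\MB$ is a \emph{wild} character variety in the sense of Boalch \cite{Bo01,Bo14}. Hausel, Mereb and Wong \cite{HMW} counted its points when the irregular poles have regular semisimple leading terms, and their conjectural formula for its mixed Hodge polynomial points to a wild version of \eqref{eq:PW}. Such a statement also underlies the relations with link invariants proposed in \cite{STZ,DDP}; see \cite{SXY} for a recent use. It was proved by Szab\'o \cite{Sz} for the Painlev\'e surfaces, and Oblomkov and Yun \cite{OY} obtained related results for the curves $x^p=y^q$. To our knowledge, it has remained open for the varieties of \cite{HMW} in general.

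The main obstacle is tautological generation. Markman's method \cite{Ma07} only reaches the pure part of $H^*(\MD)$, and it was carried out for irregular Higgs bundles by Lee and Lee \cite{LL}. For simple poles, purity follows from the $\CC^\times$-action that scales the Higgs field. This action moves the irregular polar parts, so the argument is lost in the wild case. We will get around this by working on $\MB$.

\subsection{Euler continuants and factorisation}
At a pole of order $r+1$, the Stokes data are $2r$ unipotent matrices $S_1,\dots,S_{2r}$, alternately upper and lower triangular. In rank two, the entries of their product are Euler continuants, which Boalch \cite{Bo18} interpreted as moment maps. Fairon and Fern\'andez \cite{FF} lifted this to noncommuting variables. They also showed that, after localisation, the resulting structure is the fusion of $r$ elementary ones, through the factorisation
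\[
 (a_1,b_1,\dots,a_r,b_r)=(1+a_1'b_1')\cdots(1+a_r'b_r')\,.
\]
The idea that we take from their work is that a wild space and a fusion product share a dense open subset, so that the former can be studied through the latter. We factorise the whole Stokes product rather than one of its entries:
\begin{equation}\label{eq:intro-fact}
 S_{2r}\cdots S_1=x_r\cdots x_1\,u_0\,,\qquad x_i=u_iS_{2i}u_i^{-1}\,,
\end{equation}
for suitable upper unitriangular matrices $u_i$. This requires no localisation, and it is now the wild space that becomes an open subset of the fusion product. Maps of this kind are the unfolding maps of Hiroe and Yamakawa \cite{HY}.

Our task is to compute the effect of \eqref{eq:intro-fact} on cohomology. In rank two, one factor is described by
\[
 (a,b)\longmapsto
 \begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\b&1\end{pmatrix}\begin{pmatrix}1&-a\\0&1\end{pmatrix}
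 =\begin{pmatrix}1+ab&-a^2b\\ b&1-ab\end{pmatrix}.
\]
This map from the plane to the cone of unipotent matrices is neither injective nor surjective. However, once the first column is fixed, source and target are both empty, both a point, or both a line. Proposition \ref{prop:unip} extends this observation to any rank, by induction from the block case of dimension vector $(n-1,1)$. The map in question was considered by Trinh \cite{Tr}, who conjectured that it induces homotopy equivalences over the cosets of a Borel subgroup, and who related it to the full twist in link homology.

\subsection{Main results}
We consider all the generic wild character varieties of \cite{HMW}. The main result is Theorem \ref{thm:main}, which states that \eqref{eq:PW} holds for them. As consequences, we obtain in Corollary \ref{cor:main} that $H^*(\MB)$ is generated by tautological classes, that $H^*(\MD)$ is pure, and that $\MB$ satisfies the curious hard Lefschetz theorem. The last statement gives the curious Poincar\'e duality predicted by the formula of \cite{HMW}.

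The new ingredient is Theorem \ref{thm:res}. It says that a pole of order $r+1$ can be traded for a simple pole and $r$ punctures with unipotent monodromy, without changing the cohomology ring or its mixed Hodge structure. It also says that $H^*(\MB)$ is a quotient of the cohomology of a smooth tame character variety. The passage from there to \eqref{eq:PW} follows the strategy of \cite{MS,HMMS,MSY}, and it relies on theorems of Mellit \cite{Me} and of Maulik, Shen and Yin \cite{MSY}.

\medskip
\noindent\textbf{Layout of the article.} Section \ref{sec:prelim} introduces the moduli spaces and states the known results that we need. In Section \ref{sec:result}, we factorise the Stokes data and state our theorems. Theorem \ref{thm:res} is proved in Section \ref{sec:proof-res}, and Theorem \ref{thm:main} in Section \ref{sec:proof-main}.

\section{Wild character varieties and Hitchin systems}\label{sec:prelim}

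Cohomology has rational coefficients. We put $G=\GL_n(\CC)$, with diagonal torus $T$. We write $U_+$ and $U_-$ for the upper and lower unitriangular subgroups, and $B_\pm=TU_\pm$.

\subsection{Betti spaces}
Let $\Sigma$ be a compact Riemann surface of genus $g$ with marked points $p_1,\dots,p_m$. Fix integers $r_j\geq0$ and matrices $t_j\in T$ with $\prod_j\det t_j=1$. The point $p_j$ is called \emph{irregular} if $r_j\geq1$, and then we set $H_j=T$. Otherwise it is called \emph{simple}, and $H_j$ is the centraliser of $t_j$, which we take to be block diagonal. We always assume $H_1=T$. If there is an irregular point, we take $p_1$ to be one.

\begin{defn}\label{def:generic}
A tuple of diagonal matrices is \emph{generic} if, for $0<l<n$, there is no way to select $l$ diagonal entries from each matrix so that the product of all the selected entries is $1$.
\end{defn}

Assume that $t=(t_j)$ is generic. Consider the solutions of
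\begin{equation}\label{eq:wild}
 \prod_{i=1}^g[A_i,B_i]\ \prod_{j=1}^m c_j\,S_{j,2r_j}\cdots S_{j,1}\,t_j\,c_j^{-1}=1\,,
\end{equation}
where $A_i,B_i,c_j\in G$, and $S_{j,i}$ lies in $U_+$ for odd $i$ and in $U_-$ for even $i$. The group $G$ conjugates $A_i,B_i$ and multiplies each $c_j$ on the left. The group $H_j$ multiplies $c_j$ on the right and conjugates the $S_{j,i}$. The action of $G\times\prod_jH_j$ is free modulo scalars, and the quotient $\MB$ is a smooth affine variety \cite{Bo14,HMW}. We denote its dimension by $2d$, and we assume that it is nonempty with $d\geq1$. It is called \emph{tame} if all the $r_j$ vanish.

\subsection{Tautological classes}\label{ss:taut}
Write $\CC^n=\bigoplus_aV_{j,a}$ for the block decomposition defined by $H_j$. After tensoring with the dual of the line $V_{1,1}$, the scalars act trivially on these representations. So each $V_{j,a}$ gives a vector bundle $L_{j,a}$ on $\MB$, with $L_{1,1}$ trivial. In the same way, $\CC^n$ gives a family of local systems on the complement of small discs around the $p_j$.

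Choose a logarithm of $t_j$ in the centre of the Lie algebra of $H_j$, and contract $U_\pm$ linearly to the identity. This joins the monodromy around $p_j$ to $1$ by an $H_j$-equivariant path. We use this path to glue $\bigoplus_aL_{j,a}$ over the disc, and we obtain a topological vector bundle $\EE$ on $\Sigma\times\MB$.

\begin{defn}
The \emph{tautological classes of level $k$} are the classes $\ch_k(L_{j,a})$ and the slant products $\ch_k(\EE)/\gamma$ with $\gamma\in H_*(\Sigma)$. We let $C_kH^*$ be the span of the products of tautological classes whose levels add up to at most $k$.
\end{defn}

Another choice of logarithms changes $\ch_k(\EE)/[\Sigma]$ by a combination of the $\ch_{k-1}(L_{j,a})$, so it does not affect $C_\bullet$.

\subsection{Dolbeault spaces}\label{ss:Dol}
Put $D=\sum_j(r_j+1)p_j$. At each irregular point, fix a diagonal polar part $Q_j$ of order $r_j$ whose leading coefficient has distinct eigenvalues. Let $\lambda_j$ be central elements of the Lie algebras of the $H_j$, with traces adding up to zero. We consider Higgs bundles $\varphi\colon E\to E\otimes K_\Sigma(D)$ of rank $n$ and fixed degree, subject to the following conditions.
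\begin{itemize}
\item At an irregular point, $\varphi$ is locally conjugate to $dQ_j+\lambda_j\,dz/z$ up to holomorphic terms.
\item At a simple point, $E$ carries a flag of type $H_j$. The residue of $\varphi$ preserves it, and acts on its graded pieces by the scalars given by $\lambda_j$.
\end{itemize}
For parabolic weights $\alpha$, let $\MD(\lambda,\alpha)$ be the moduli space of stable objects. Its universal bundle has eigenlines at the irregular points and graded pieces at the simple ones. We normalise it so that the first eigenline at $p_1$ is trivial.

\begin{thm}[\cite{Sa,Bo01,BB}]\label{thm:NAH}
For generic $t$, there are residues $\lambda$ and weights $\alpha$, given by the absolute values and the arguments of the entries of $t$, for which semistability implies stability and $\MB$ is diffeomorphic to $\MD:=\MD(\lambda,\alpha)$.
\end{thm}

This is the diffeomorphism which enters \eqref{eq:PW}. It comes from one space of solutions of Hitchin's equations on a fixed smooth bundle, taken modulo gauge transformations with limits in $H_j$ at $p_j$. Hence, as in \cite[\S5]{HT}, it identifies $\EE$ and the $L_{j,a}$ topologically with the universal bundle and its eigenlines or graded pieces, for a suitable choice of logarithms. In particular, $C_\bullet$ has the same meaning on both sides.

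Let $h\colon\MD\to\Af=\bigoplus_{i=1}^nH^0(\Sigma,K_\Sigma(D)^i)$ be the characteristic polynomial map. It is projective, and the perverse filtration is
\[
 P_kH^*(\MD)=\operatorname{Im}\Big(H^*\big(\Af,{}^p\tau_{\leq k+d}\,Rh_*\QQ\big)\to H^*(\MD)\Big)\,.
\]
The relative hard Lefschetz theorem \cite{BBD} gives
\begin{equation}\label{eq:RHL}
 \dim\Gr^P_{d-k}H^*(\MD)=\dim\Gr^P_{d+k}H^*(\MD)\,.
\end{equation}

We perturb $\alpha$ slightly, without changing $\MD$, so that semistability implies stability for all residues. We will use two standard facts on these moduli spaces, for which we refer to \cite{Yo,Ma94,DDP}.
\begin{itemize}
\item[(D1)] When the residues move along a line $\CC$, the moduli spaces form a smooth family $\Mc\to\CC$ with a universal bundle, and $h\colon\Mc\to\Af\times\CC$ is projective.
\item[(D2)] For general residues, blow up the total space of $K_\Sigma(D)$ at the eigenvalues of the residues over the simple points. The strict transforms of the spectral curves are integral and locally planar of arithmetic genus $d$, and they are parametrised by a $d$-dimensional affine subspace of $\Af$. The moduli space is their relative compactified Jacobian. The bundle $E$ is the direct image of the spectral sheaf. Its eigenlines and graded pieces are the direct images of the restrictions of that sheaf to the parts of the curve above the corresponding eigenvalues. All of this holds in families.
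\end{itemize}
Integrality in (D2) comes from the residue theorem: a proper component would give a vanishing partial sum of residues.

\subsection{The tame case}

\begin{thm}\label{thm:tame}
Let $X$ be a generic tame character variety of dimension $2d$, with $H_1=T$.
\begin{enumerate}
\item[(i)] The ring $H^*(X)$ is generated by tautological classes.
\item[(ii)] There is a class $\omega\in W_4H^2(X,\CC)$ such that, for all $i$ and $k\geq0$,
\[
 \omega^k\colon\Gr^W_{2d-2k}H^i(X,\CC)\xrightarrow{\ \sim\ }\Gr^W_{2d+2k}H^{i+2k}(X,\CC)\,.
\]
\item[(iii)] We have $W_{2k}H^*(X)=W_{2k+1}H^*(X)=C_kH^*(X)$.
\end{enumerate}
\end{thm}

Part (i) is proved on the Dolbeault side by Markman's method \cite{HMMS,LL}; the cohomology is pure there by \cite{HRV}. Part (ii) is the main theorem of \cite{Me}. Part (iii) follows from (i) by Shende's argument \cite{Sh}, which we recall in order to account for the punctures.

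Regard a triangulation of $\Sigma$ as a constant simplicial scheme. The universal local system and its eigenbundles define an algebraic map from $\Sigma\times X$ to the homotopy pushout $\Pi$ of
\[
 BG\longleftarrow\coprod_jB(\ZZ\times H_j)\longrightarrow\coprod_jBH_j\,,
\]
where the left arrow sends $1\in\ZZ$ to $t_j$. The class $\ch_k(\EE)$ is pulled back from $H^{2k}(\Pi)$. By the Mayer--Vietoris sequence, this group is an extension of a Hodge structure of type $(k,k)$ by a quotient of $\bigoplus_jH^1(B\ZZ)\otimes H^{2k-2}(BH_j)$, which has type $(k-1,k-1)$. The slant products of the latter classes lie in $C_{k-1}$. Thus each tautological class of level $k$ has type $(k,k)$ for Deligne's bigrading, up to an element of $C_{k-1}\otimes\CC$. This bigrading is multiplicative, so (i) implies (iii).

\section{Factorisation of Stokes data and the $P=W$ theorem}\label{sec:result}

From now on, there is at least one irregular point.

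\subsection{The factorisation}
Replace each irregular point $p_j$ by $r_j+1$ nearby punctures, labelled $(j,r_j),\dots,(j,0)$ in this order, and keep the simple points. Let $\Tc$ be the set of tuples $\tau=(\tau_k)$ in $T$, indexed by all these punctures, such that $\tau_j=t_j$ at the simple points and $\prod_k\det\tau_k=1$. For generic $\tau\in\Tc$, let $X_\tau$ be the quotient by $G$ of the space of solutions of
\begin{equation}\label{eq:tame}
 \prod_{i=1}^g[A_i,B_i]\ \prod_kx_k=1\,.
\end{equation}
Here $x_j$ is conjugate to $t_j$ at a simple point. For $k=(j,i)$, the matrix $x_k$ comes with an invariant full flag $F_k$, on whose graded pieces it acts by the entries of $\tau_k$. We call $\tau$ \emph{regular} if every $\tau_{j,i}$ has distinct entries. In that case the flags are determined by the matrices, and $X_\tau$ is a tame character variety.

By genericity, the matrices in \eqref{eq:tame} act irreducibly on $\CC^n$. So $\PGL_n$ acts freely and properly. Moreover, if we vary the $A_i,B_i$ and conjugate each $x_k$ separately, the differential of the left-hand side of \eqref{eq:tame} is onto $\mathfrak{sl}_n$, because its annihilator is the common centraliser. We will refer to this as \emph{transversality}. It shows that the $X_\tau$ form a smooth family over the generic locus of $\Tc$.

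Write $\tau^-$ for a diagonal matrix $\tau$ with its entries in reverse order, and put
\[
 \Tc_t=\big\{\tau\in\Tc\ \big|\ \tau^-_{j,r_j}\cdots\tau^-_{j,1}\,\tau_{j,0}=t_j\ \text{ for every irregular }p_j\big\}\,.
\]
This set contains the generic point $\tau^\circ$ given by $\tau^\circ_{j,0}=t_j$ and $\tau^\circ_{j,i}=1$ for $i\geq1$. It also contains regular points arbitrarily close to $\tau^\circ$.

\begin{lem}\label{lem:embed}
For generic $\tau\in\Tc_t$, there is an open embedding $\iota_\tau\colon\MB\to X_\tau$, which depends algebraically on $\tau$. Its image is the locus where $F_{j,i}$ is opposite to $F_{j,0}$ for all $j$ and all $i\geq1$. If $\tau$ is regular, then $\iota_\tau^*\,C_kH^*(X_\tau)=C_kH^*(\MB)$.
\end{lem}

\begin{proof}
We work at one irregular point and drop the index $j$. Choose a frame $c\in G$ in which $F_0$ is the standard flag. On the given locus, we can write uniquely
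\[
 x_0=u_0\tau_0\,,\qquad x_i=u_iv_i\tau_i^-u_i^{-1}\,,\qquad u_0,u_i\in U_+\,,\quad v_i\in U_-\,,
\]
where $F_i$ is the flag fixed by $u_iB_-u_i^{-1}$. Therefore
\begin{equation}\label{eq:fact}
 x_r\cdots x_0=u_r\cdot v_r\tau_r^-(u_r^{-1}u_{r-1})\cdots v_1\tau_1^-(u_1^{-1}u_0)\,\tau_0\,.
\end{equation}
The frame is defined up to $B_+$, and the condition $u_r=1$ fixes it up to $T$. The elements $u_i^{-1}u_{i-1}$ and $v_i$ are then free coordinates. Moving the diagonal factors to the right turns \eqref{eq:fact} into $S_{2r}\cdots S_1t$, hence \eqref{eq:tame} into \eqref{eq:wild}. This defines $\iota_\tau$.

The graded pieces of $F_0$ pull back to the bundles $L_{j,a}$. So do those of $F_i$, in reverse order, because $F_i$ is opposite to $F_0$. To compare the two bundles $\EE$, take a disc containing the $r+1$ punctures. Outside these discs the bundles agree. Both extensions over the disc are induced from $T$-equivariant families parametrised by $S_1,\dots,S_{2r}$. Contracting these matrices to the identity makes all the $x_i$ diagonal. The two extensions then coincide, provided that $\log t$ is the sum of the logarithms chosen at the $r+1$ punctures. So $\iota_\tau^*$ maps the tautological classes of each level onto those of the same level.
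\end{proof}

Finally, let $M^{\uni}$ be the space obtained from $X_{\tau^\circ}$ by forgetting the flags $F_{j,i}$ with $i\geq1$. In $M^{\uni}$, the corresponding $x_{j,i}$ are arbitrary unipotent matrices.

\subsection{The results}

\begin{thm}\label{thm:res}
Let $t$ be generic.
\begin{enumerate}
\item[(i)] The composite $\MB\to X_{\tau^\circ}\to M^{\uni}$ induces an isomorphism $H^*(M^{\uni})\cong H^*(\MB)$.
\item[(ii)] For $\tau\in\Tc_t$ close to $\tau^\circ$, the map $\iota_\tau^*\colon H^*(X_\tau)\to H^*(\MB)$ is surjective.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:main}
For all $n$, $g$, $m$, all $r_1,\dots,r_m$ and every generic $t$, the diffeomorphism of Theorem \ref{thm:NAH} gives
\[
 P_kH^*(\MD)=C_kH^*=W_{2k}H^*(\MB)=W_{2k+1}H^*(\MB)\qquad\text{for all }k\,.
\]
\end{thm}

\begin{cor}\label{cor:main}
The ring $H^*(\MB)$ is generated by tautological classes, and the mixed Hodge structure of $\MD$ is pure. Furthermore, Theorem \ref{thm:tame}(ii) holds with $\MB$ in place of $X$.
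\end{cor}

\section{Proof of Theorem \ref{thm:res}}\label{sec:proof-res}

We first study a single factor of \eqref{eq:intro-fact} in \S\ref{ss:prep}. Part (i) is deduced in \S\ref{ss:uni}, and part (ii) in \S\ref{ss:vary}.

\subsection{Preparation for the proof}\label{ss:prep}
A variety is called \emph{rationally smooth} if it is a rational homology manifold. Its dualising complex is then a shift of $\QQ$. So a morphism $f$ between rationally smooth varieties of the same dimension has a \emph{trace} $f_!\QQ\to\QQ$, which is Verdier dual to $\QQ\to f_*\QQ$. All functors on sheaves are derived.

Let $\Uc\subset G$ be the variety of unipotent matrices. It is irreducible of dimension $n^2-n$, and it is rationally smooth \cite{BM}. Consider
\[
 \Phi\colon U_+\times U_-\longrightarrow\Uc\,,\quad \Phi(u,v)=uvu^{-1}\,,\qquad\text{and}\qquad q\colon\Uc\longrightarrow G/U_+\,.
\]

\begin{prop}\label{prop:unip}
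The trace $\Phi_!\QQ\to\QQ$ becomes an isomorphism after applying $q_!$.
\end{prop}

We begin with the block case. Let $\xi$ be the last coordinate function on $\CC^n$, and let $K=\ker\xi$. Put
\[
 \Uc'=\{(x,v)\in\Uc\times\CC^n\mid xv=v,\ \xi(v)=1\}\,.
\]
Let $N_+\subset U_+$ and $N_-\subset U_-$ be the subgroups whose off-diagonal entries lie in the last column and in the last row, respectively. Let $\Uc_{\GL_{n-1}}$ be the unipotent variety of the upper left block. Then
\begin{equation}\label{eq:Uprime}
 N_+\times N_-\times\Uc_{\GL_{n-1}}\xrightarrow{\ \sim\ }\Uc'\,,\qquad (a,b,y)\longmapsto(abya^{-1},\,ae_n)\,.
\end{equation}
So $\Uc'$ is rationally smooth of dimension $n^2-n$.

\begin{lem}\label{lem:block}
Let $\Phi'\colon\Uc'\to\Uc$ be the projection, and let $q'\colon\Uc\to\Hom(K,\CC^n)$ be the map $x\mapsto(x-1)|_K$. The trace $\Phi'_!\QQ\to\QQ$ becomes an isomorphism after applying $q'_!$.
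\end{lem}

\begin{proof}
By duality, it suffices to show that $\Phi'$ induces an isomorphism in cohomology over every open subset $O\subset\Hom(K,\CC^n)$. Write $\nu=x-1$. Let
\[
 K'=\bigcap_{i\geq0}\ker(\xi\nu^i)
\]
be the largest $\nu$-invariant subspace of $K$. It only depends on $\phi=\nu|_K$. Let $\Uc_k\subset\Uc$ and $\Uc_k'\subset\Uc'$ be the loci where $\dim K'=k$, and put $l=n-k$.

\textbf{Step 1: The strata are homotopy equivalent.} Let $Y_k$ be the variety of those $\phi$ for which $\dim K'=k$ and $\phi|_{K'}$ is nilpotent. Fix $\phi\in Y_k$. An extension $\nu$ of $\phi$ to $\CC^n$ is nilpotent if and only if the induced map $\bar\nu$ on $\CC^n/K'$ is nilpotent. Two such induced maps differ by $w\xi$ with $w\in\CC^n/K'$, and
\[
 \det(s-\bar\nu-w\xi)=\det(s-\bar\nu)\,\big(1-\xi(s-\bar\nu)^{-1}w\big)\,.
\]
This is an affine function of $w$. It is injective, because the covectors $\xi\bar\nu^i$ span the dual of $\CC^n/K'$. So it is a bijection onto the monic polynomials of degree $l$, and exactly one $\bar\nu$ is nilpotent. It follows that the fibre of $\Uc_k$ over $\phi$ is an affine space modelled on $K'$, with coordinate $\nu e_n$.

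This nilpotent $\bar\nu$ has a cyclic covector $\xi$, so its kernel contains a unique vector $\bar v$ with $\xi(\bar v)=1$. A vector $v$ with $\xi(v)=1$ determines one extension of $\phi$ with $\nu v=0$, and this extension is nilpotent exactly when $v$ lifts $\bar v$. So the fibre of $\Uc'_k$ is also an affine space modelled on $K'$. Thus $\Uc_k$ and $\Uc'_k$ are affine bundles of rank $k$ over $Y_k$, and $\Uc'_k\to\Uc_k$ is a homotopy equivalence over $O$.

\textbf{Step 2: The strata have codimension $k$.} On $\Uc_k$ we have $\xi\nu^l=0$. The covectors $\xi\nu,\dots,\xi\nu^{l-1}$ are arbitrary, as long as together with $\xi$ they are independent. Once they are fixed, $\nu$ is given by a nilpotent endomorphism of $K'$ and by a linear map from a complement of $K'$ to $K'$. This description is locally trivial. So $\Uc_k$ is irreducible and rationally smooth, of dimension
\[
 n(l-1)+(k^2-k)+kl=n^2-n-k\,.
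\]
By Step 1, the same holds for $\Uc'_k$.

\textbf{Step 3: The Thom classes match.} On the open set $\Uc_{\leq k}=\bigcup_{i\leq k}\Uc_i$, the covectors $\xi,\dots,\xi\nu^{l-1}$ are independent. The class of $\xi\nu^l$ modulo their span is a section of a vector bundle of rank $k$, with zero set $\Uc_k$. Let $\theta\in H^{2k}(\Uc_{\leq k},\Uc_{<k})$ be its localised Euler class. The zero set has codimension $k$, so $\theta$ is dual to a positive multiple of $[\Uc_k]$, see \cite[\S14.1]{Fu}. As both varieties are rationally smooth, multiplication by $\theta$ is an isomorphism
\[
 H^{*-2k}(\Uc_k)\xrightarrow{\ \sim\ }H^*(\Uc_{\leq k},\Uc_{<k})\,,
\]
and the same is true over $O$. The pull-back of the section to $\Uc'_{\leq k}$ has zero set $\Uc'_k$, again of codimension $k$. So $\Phi'^*\theta$ gives the analogous isomorphism for $\Uc'$. By Step 1, $\Phi'^*$ is an isomorphism on these relative groups over $O$. The five lemma and induction on $k$ finish the proof.
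\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unip}]
We use induction on $n$, the case $n=1$ being trivial. Write $u=a\bar u$ and $v=b'\bar v$, with $a\in N_+$, $b'\in N_-$, and $\bar u,\bar v$ in the unitriangular subgroups $\bar U_\pm$ of $\GL_{n-1}$. If $b=\bar ub'\bar u^{-1}$, then
\[
 \Phi(u,v)=a\,b\,(\bar u\bar v\bar u^{-1})\,a^{-1}\,.
\]
In the coordinates \eqref{eq:Uprime}, this says that $\Phi=\Phi'\circ(\mathrm{id}\times\mathrm{id}\times\bar\Phi)$, where $\bar\Phi$ is the map for $\GL_{n-1}$.

The coset $abya^{-1}U_+=abyU_+$ only depends on $a$, $b$ and $y\bar U_+$. By induction, the trace of $\mathrm{id}\times\mathrm{id}\times\bar\Phi$ becomes an isomorphism on $G/U_+$. Next, for $x\in\SL_n$, the restriction $x|_K$ determines the coset $xN_+$. So $q$ factors through $q'$, and Lemma \ref{lem:block} gives the same conclusion for the trace of $\Phi'$.
\end{proof}

\begin{cor}\label{cor:basechange}
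Let $Y\to G/U_+$ be a morphism of varieties, and let
\[
 \Phi_Y\colon(U_+\times U_-)\times_{G/U_+}Y\longrightarrow\Uc\times_{G/U_+}Y
\]
be the base change of $\Phi$. If its source and target are rationally smooth of the same pure dimension, then $\Phi_Y$ induces an isomorphism in cohomology.
\end{cor}

\begin{proof}
The trace of $\Phi$ pulls back to a morphism $\Phi_{Y!}\QQ\to\QQ$. By Proposition \ref{prop:unip} and base change, it induces an isomorphism on $H_c^*$. Since $\Phi_Y^!\QQ=\QQ$, this morphism is the trace of $\Phi_Y$ multiplied by a locally constant function on the source. That function vanishes nowhere, because the induced map is injective in top degree. So the trace of $\Phi_Y$ is an isomorphism on $H^*_c$, and its Poincar\'e dual is $\Phi_Y^*$.
\end{proof}

\subsection{The unipotent model}\label{ss:uni}
We prove Theorem \ref{thm:res}(i). Let $R^{\uni}$ be the space of solutions of \eqref{eq:tame} that defines $M^{\uni}$, together with a frame $c_j$ adapted to $F_{j,0}$ at each irregular point. In these frames, $x_{j,0}\in U_+t_j$ and $x_{j,i}\in\Uc$ for $i\geq1$. Let $R$ be the space obtained by replacing each of these $x_{j,i}\in\Uc$ by a pair $(u_{j,i},v_{j,i})\in U_+\times U_-$, with $x_{j,i}=\Phi(u_{j,i},v_{j,i})$.

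The connected group $(G\times\prod_jB_+)/\CC^\times$ acts freely on both spaces. By Lemma \ref{lem:embed}, the equivariant map $R\to R^{\uni}$ induces $\MB\to M^{\uni}$ on the quotients. By the spectral sequence of the Borel construction, it suffices to show that $H^*(R^{\uni})\cong H^*(R)$.

We make the replacements one at a time, in the order $i=1,\dots,r_j$ at each irregular point. By transversality, the product of any intermediate space with a ball in $\SL_n$ is locally isomorphic to a product of a manifold with copies of $\Uc$. So all these spaces are rationally smooth of the same dimension.

Suppose that $x_1,\dots,x_{i-1}$ have been replaced at a given point. As in \eqref{eq:fact},
\[
 x_{i-1}\cdots x_1x_0=y_i\,v_{i-1}y_{i-1}\cdots v_1y_1\,t\,,
\]
where $y_i=u_{i-1}$ and $y_e=u_e^{-1}u_{e-1}$ for $e<i$. The elements $y_1,\dots,y_i\in U_+$ are free coordinates. The relation \eqref{eq:tame} now says that $x_iy_i$ is a prescribed function of the remaining variables. In other words, the current space is $\Uc\times_{G/U_+}Y$, where $Y$ is the variety of the remaining variables, and the replacement of $x_i$ is the map $\Phi_Y$. Corollary \ref{cor:basechange} applies, and part (i) follows.

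\subsection{Varying the eigenvalues}\label{ss:vary}
To move away from $\tau^\circ$, we need the following lemma. It is a variant of a result of Mellit \cite{Me}, and we prove it by his method, which is based on Deodhar's decomposition \cite{De}.

\begin{lem}\label{lem:const}
Let $\Delta\subset\Tc$ be a small ball of generic parameters, and let $X_\Delta$ be the total space of the family over it. For every $\tau\in\Delta$, the restriction $H^*(X_\Delta)\to H^*(X_\tau)$ is an isomorphism.
\end{lem}

\begin{proof}
Write $U=U_+$. Let $\pi\colon Z\to\Tc$ be the space of solutions of \eqref{eq:tame} in which $F_{1,0}$ is the standard flag. Over the generic locus, $\pi$ is a submersion and $X_\tau$ is the free quotient of $Z_\tau$ by $B_+/\CC^\times$. By Poincar\'e duality and the Borel construction, it suffices to prove that the cohomology sheaves of $\pi_!\QQ$ are locally constant on the generic locus. For this we may cut $Z$ into locally closed pieces, and we may add or remove affine bundles.

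\textbf{Step 1: Separating the variables.} After a cyclic rotation, \eqref{eq:tame} reads $\tau_{1,0}\,u\,Y_1\cdots Y_s=1$. Here $u\in U$, and each $Y_i$ is a commutator or one of the other $x_k$. Insert a free variable in $U$ after each $Y_i$. This multiplies $Z$ by an affine space, since the new variables can be moved to the left by conjugating the data that define the $Y_i$.

Now fix the Bruhat cell of each $A_i$, each $B_i$ and each flag, and represent Weyl group elements by permutation matrices. Up to affine bundles, we may write $A=a_1\mu a_2$ and $B=b_1\mu'b_2$. Here $\mu=w\eta$ and $\mu'=w'\eta'$, with free $\eta,\eta'\in T$ and free $a_1,a_2,b_1,b_2\in U$. Then
\[
 [A,B]=a_1\,\mu\,(a_2b_1)\,\mu'\,(b_2a_2^{-1})\,\mu^{-1}\,(a_1^{-1}b_2^{-1})\,\mu'^{-1}\,b_1^{-1}\,.
\]
The three brackets and $b_1$ are free coordinates on $U^4$. The outer factors are absorbed by the neighbouring free variables.

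Likewise, a puncture with a full flag contributes $a\,w\tau_k\,u'\,w^{-1}a^{-1}$ with free $a,u'\in U$, and the factors $a^{\pm1}$ are absorbed. For a simple point, the conjugacy class is $G\times_P t_jN$, where $P=H_jN$ is the standard parabolic subgroup. We get the same expression, with $u'\in N$ and with $w$ of minimal length in its coset. Then $w(U\cap H_j)w^{-1}\subset U$, so at the cost of an affine factor we may let $u'$ range over $U$.

We are left with a product of monomial matrices separated by free elements of $U$. Choose a reduced word for each $w$, and the reversed word for $w^{-1}$. Let $M_i(z)$ be the continuant matrix $\left(\begin{smallmatrix}z&1\\1&0\end{smallmatrix}\right)$ placed in rows and columns $i,i+1$. If $w=s_{i_1}\cdots s_{i_e}$ is reduced, the products $M_{i_1}(z_1)\cdots M_{i_e}(z_e)$ parametrise $UwU/U$. We push the remaining unipotent factors to the right. Up to an affine factor, the equation then says that a certain word lies in $U$. The letters of this word are the $\tau_k$, the $\eta^{\pm1}$ and $\eta'^{\pm1}$, and matrices $M_i(z)$, each with its own variable $z$.

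\textbf{Step 2: Gauss decomposition.} Read the word from the left, and let $\mu$ be the monomial matrix such that the partial product lies in $U\mu U$. A diagonal letter multiplies $\mu$ on the right. For a letter $M_i(z)$, we move the unipotent factor on the right of $\mu$ past it. This only shifts $z$ by a regular function of the earlier variables. There are then three cases.
\begin{itemize}
\item If $\mu$ conjugates the $i$-th simple root subgroup into $U$, then $\mu$ becomes $\mu s_i$ for every $z\in\CC$.
\item If it does not and $z=0$, then $\mu$ becomes $\mu s_i$.
\item If it does not and $z\neq0$, then columns $i$ and $i+1$ of $\mu$ are multiplied by $z$ and $-z^{-1}$. This follows from
\[
 \begin{pmatrix}z&1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\z^{-1}&1\end{pmatrix}\begin{pmatrix}z&0\\0&-z^{-1}\end{pmatrix}\begin{pmatrix}1&z^{-1}\\0&1\end{pmatrix}.
\]
\end{itemize}
We call the letter a \emph{crossing} in the first two cases and a \emph{stay} in the third. Fixing the case of every letter cuts out a locally closed piece. It is the product of an affine space with the set of $\tau$, of $\eta,\eta'\in T$ and of stay variables $z\in\CC^\times$ for which the final $\mu$ equals $1$. We only consider pieces where the final permutation is trivial, as the others are empty.

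\textbf{Step 3: The image of a piece.} Each stay variable, and each entry of an $\eta$ or $\eta'$, occurs in one row of the final $\mu$ with exponent $1$ and in one row with exponent $-1$. Join these two rows by an edge. If the resulting graph is connected, these variables define a surjective homomorphism onto $T\cap\SL_n$. Since $\det\mu=1$, the piece is then a locally trivial fibration over $\Tc$.

Otherwise, let $I\neq\{1,\dots,n\}$ be a connected component, and let $e$ be the number of stays joining two rows of $I$. Multiplying the equations in the rows of $I$, we find that a product of $|I|$ entries of each $\tau_k$ equals $(-1)^e$. We claim that $e$ is even, so that the piece does not meet the generic locus.

At each moment, colour the columns of $\mu$ whose nonzero entry lies in a row of $I$. A stay involves two columns of the same colour. So every letter $M_i(z)$ exchanges the colours of columns $i$ and $i+1$. Consider the letters at which both columns are coloured. The colouring just after an occurrence of $w$ equals the colouring just before the matching $w^{-1}$. This is clear for a puncture, and for a commutator it follows from the edges given by $\eta$ or $\eta'$. So these letters come in pairs. Those which are crossings are even in number, because each one transposes two rows of $I$ in the order of their columns, and the final permutation is trivial. The remaining ones are the $e$ stays, which proves the claim.
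\end{proof}

We can now prove Theorem \ref{thm:res}(ii). Take a small ball $\Delta$ around $\tau^\circ$ such that $\Delta\cap\Tc_t$ is connected. The composites
\[
 H^*(X_\Delta)\xrightarrow{\ \sim\ }H^*(X_\tau)\xrightarrow{\ \iota_\tau^*\ }H^*(\MB)\,,\qquad\tau\in\Delta\cap\Tc_t\,,
\]
are induced by homotopic maps, so they are equal. The one at $\tau^\circ$ is surjective by part (i). Hence they all are. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof-main}

\subsection{The weight filtration}\label{ss:weight}
Choose a regular $\tau\in\Tc_t$ close to $\tau^\circ$. Then $X_\tau$ is a tame character variety of dimension $2d$. By Theorem \ref{thm:res}, $\iota_\tau^*$ is a surjective morphism of mixed Hodge structures, so it is surjective on each step of the weight filtration. Theorem \ref{thm:tame} and Lemma \ref{lem:embed} show that $H^*(\MB)$ is generated by tautological classes, and that
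\begin{equation}\label{eq:WC}
 W_{2k}H^*(\MB)=W_{2k+1}H^*(\MB)=C_kH^*(\MB)\,.
\end{equation}
Moreover, the maps
\begin{equation}\label{eq:surj}
 (\iota_\tau^*\omega)^k\colon\Gr^W_{2d-2k}H^i(\MB,\CC)\longrightarrow\Gr^W_{2d+2k}H^{i+2k}(\MB,\CC)
\end{equation}
are quotients of isomorphisms, so they are surjective.

\subsection{The perversity of tautological classes}
We recall the result of Maulik, Shen and Yin. Let $\Cc\to S$ be a flat projective family of integral locally planar curves over a smooth base, with a section $\sigma$ through the smooth locus of the fibres. Assume that the relative compactified Jacobian $f\colon J\to S$ has smooth total space. Let $P_kH^*(J)$ be the image of $H^*(S,{}^p\tau_{\leq k+\dim S}Rf_*\QQ)$.

Let $\mathcal P$ be Arinkin's Poincar\'e sheaf on $J\times_SJ$ \cite{Ar}. Write $\mathrm{RR}$ for the Riemann--Roch transformation of \cite[Chapter 18]{Fu}, and $T_Y$ for the virtual tangent bundle of a local complete intersection $Y$. Put
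\[
 \mathfrak F=\td(-T_{J\times_SJ})\cap\mathrm{RR}(\mathcal P)=\sum_k\mathfrak F_k\,,
\]
where $\mathfrak F_k$ has codimension $k$. Each $\mathfrak F_k$ acts on $H^*(J)$ as a correspondence.

\begin{thm}[\cite{MSY}]\label{thm:MSY}
We have $P_k\cup P_l\subset P_{k+l}$, and $\mathfrak F_k(\beta)\in P_kH^*(J)$ for every $\beta\in H^*(J)$.
\end{thm}

\begin{prop}\label{prop:CP}
We have $C_kH^*(\MD)\subset P_kH^*(\MD)$.
\end{prop}

\begin{proof}
Take a general line of residues through $\lambda$, with coordinate $s$ vanishing at $\lambda$. Let $\Mc\to\CC$ be the family in (D1). Remove from the line $0$ and the finitely many other values where (D2) fails. What remains of $\Mc$ is a smooth relative compactified Jacobian $J\to S$, with $S$ smooth of dimension $d+1$.

The spectral curves are \'etale over the irregular point $p_1$. So the first eigenvalue at $p_1$ gives a section $\sigma$ through the smooth locus, which we also use to identify the Jacobians of different degrees. Let $\mathcal F$ be the universal sheaf on $Y=\Cc\times_SJ$ which is trivial along $\sigma$. This is the normalisation that makes $L_{1,1}$ trivial.

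\textbf{Step 1: General residues.} We argue as in the application to Hitchin systems in \cite{MSY}. Let $\mathrm{aj}\colon\Cc\to J$ be the Abel--Jacobi map, which is a proper local complete intersection morphism. The sheaf $\mathcal P$ is flat over each factor, and it pulls back along $\mathrm{aj}\times\mathrm{id}$ to $\mathcal F\otimes\mathcal L$ for a line bundle $\mathcal L$ on $\Cc$ \cite{Ar}. So $\mathfrak F$ pulls back to
\[
 \mathfrak G=\sum_k\mathfrak G_k=\td(-T_Y)\cap\mathrm{RR}(\mathcal F\otimes\mathcal L)\,.
\]
By Theorem \ref{thm:MSY},
\begin{equation}\label{eq:Gk}
 \mathrm{pr}_{J*}(\beta\cap\mathfrak G_k)=\mathfrak F_k(\mathrm{aj}_*\beta)\in P_kH^*(J)\qquad\text{for all }\beta\in H^*(\Cc)\,.
\end{equation}
Let $\rho\colon Y\to\Sigma\times J$ be the finite projection. Since $T_Y=T_\Cc+T_J-T_S$, the Riemann--Roch theorem gives, for every virtual vector bundle $N$ on $\Cc$,
\[
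 \ch\rho_*(\mathcal F\otimes N)=\rho_*\big(\ch(N\otimes\mathcal L^{-1})\,\td(T_\Cc-T_S-T_\Sigma)\cap\mathfrak G\big)\,.
\]
The factor in front of $\mathfrak G$ comes from $\Cc$.

For $N=\mathcal O$, the left-hand side is $\ch(\EE)$. Its component $\ch_k(\EE)$ only involves the $\mathfrak G_i$ with $i\leq k$, so $\ch_k(\EE)/\gamma\in P_k$ by \eqref{eq:Gk}. Next, let $N$ be the structure sheaf of the divisor in $\Cc$ lying above the $a$-th eigenvalue at $p_j$. The left-hand side is then $[p_j]\times\ch(L_{j,a})$. As $\ch(N)$ has no constant term, the component of codimension $k+1$ again only involves the $\mathfrak G_i$ with $i\leq k$. So $\ch_k(L_{j,a})\in P_k$. By multiplicativity, $C_kH^*(J)\subset P_kH^*(J)$.

\textbf{Step 2: Specialisation.} A class in $C_kH^i(\MD)$ is the restriction of a class $\zeta\in C_kH^i(\Mc)$. View $\zeta$ as a morphism $\QQ\to Rh_*\QQ[i]$ on $\Af\times\CC$. By Step 1, it factors through $({}^p\tau_{\leq k+d+1}Rh_*\QQ)[i]$ over a punctured neighbourhood of $s=0$.

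Apply the nearby cycle functor $\psi_s$. It commutes with $Rh_*$ because $h$ is proper. It sends $\QQ$ to $\QQ$, both on $\Mc$ and on $\Af\times\CC$, because these are smooth over $\CC$. Finally, $\psi_s[-1]$ is exact for the perverse $t$-structure. Hence $\zeta|_{\MD}$ factors through $({}^p\tau_{\leq k+d}Rh_*\QQ)[i]$, as required.
\end{proof}

\subsection{End of the proof}
Write $H=H^*(\MB)=H^*(\MD)$. For a finite increasing filtration $F$ of $H$, put $m(F)=\sum_kk\dim\Gr_k^FH$. By Proposition \ref{prop:CP} we have $C_k\subset P_k$ for all $k$. So $m(C)\geq m(P)$, with equality only if $C=P$.

By \eqref{eq:RHL}, $m(P)=d\dim H$. By \eqref{eq:WC} and \eqref{eq:surj}, we have $\dim\Gr^C_{d+k}H\leq\dim\Gr^C_{d-k}H$ for $k\geq0$, and therefore $m(C)\leq d\dim H$. We conclude that $C=P$. Together with \eqref{eq:WC}, this proves Theorem \ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
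Generation was shown in \S\ref{ss:weight}. On $\MD$, the tautological classes are K\"unneth components of Chern classes of algebraic vector bundles, and $\Sigma$ is projective. So they are pure, and so is the ring that they generate. Finally, by Theorem \ref{thm:main} and \eqref{eq:RHL}, the sources and the targets of the surjections \eqref{eq:surj} have the same total dimension when we sum over $i$. Hence these maps are isomorphisms.
\end{proof}

\subsection{Towards the mixed Hodge polynomial}
The isomorphism in Theorem \ref{thm:res}(i) is induced by a morphism of varieties, so it preserves mixed Hodge structures. The closed formula conjectured in \cite{HMW} for the mixed Hodge polynomial of $\MB$ is thus equivalent to a statement about $M^{\uni}$, which only involves regular singularities. By Theorem \ref{thm:main}, it is also equivalent to the same formula for the perverse filtration of $\MD$. We do not prove this formula here.

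Nor do we treat ramified poles, or leading terms with repeated eigenvalues. In those cases the Stokes factors no longer fill out $U_\pm$, and a replacement for Proposition \ref{prop:unip} would be needed.

\end{document}
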